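\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{defn}[theorem]{\bf Definition}
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{prop}[theorem]{\bf Proposition}
\newtheorem{remark}[theorem]{\bf Remark}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\begin{document}

\centerline{\Large\bf An almost exponential bound}
\centerline{\Large\bf in Gromov's Betti number theorem}
\centerline{\Large\bf in Riemannian \& Alexandrov geometry}

\vskip6mm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract.} We prove that the total Betti number, over any field, of a complete
$n$-dimensional Riemannian manifold or Alexandrov space of nonnegative curvature is at most
$\exp(O(n\log n))$. Abresch's bound is $\exp(O(n^3))$, while the flat torus has total Betti number $2^n$.
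So our exponent has the order conjectured by Gromov, up to a logarithm.
The result follows from a local estimate for subsets of a space with a lower curvature bound.

\vskip6mm

\setcounter{section}{-1}

\section{Introduction}

A main purpose of distance comparison is to turn a curvature bound into a restriction on topology.
For lower bounds on sectional curvature, the basic tool is Toponogov's theorem.
Below, an Alexandrov space is complete, connected and of finite dimension $n\geq1$, and may have boundary.
Complete Riemannian manifolds with $\sec\geq\kappa$ are examples.
We write $|pq|$ for distance and $[pq]$ for a minimal geodesic.

\begin{theorem}[Toponogov]
Let $X$ be an Alexandrov space with curvature $\geq\kappa$, where $\kappa\leq0$. Given $p\in X$ and $[qr]\subset X$,
draw a triangle $\tilde p\tilde q\tilde r$ with the same side lengths in the model plane of curvature $\kappa$.
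If $s\in[qr]$ and $\tilde s\in[\tilde q\tilde r]$ satisfy $|qs|=|\tilde q\tilde s|$, then $|ps|\geq|\tilde p\tilde s|$.
\end{theorem}

In this generality the theorem is due to Burago, Gromov and Perelman ([BGP]);
Wang ([Wa]) gave a proof that works directly with the above form.
One of its strongest consequences concerns the total Betti number
$b(X;\mathbb F)=\sum_d\dim H_d(X;\mathbb F)$, where $\mathbb F$ is any field.

\begin{theorem}[Gromov]
There is a constant $B(n)$ such that $b(M;\mathbb F)\leq B(n)$ for every complete Riemannian $n$-manifold $M$
with $\sec_M\geq0$. If $\sec_M\geq-1$ and $\operatorname{diam}M\leq D$, there is a bound depending only on $n$ and $D$.
\end{theorem}

\begin{remark}{\rm
(0.3.1) Gromov ([Gr]) conjectured that one can take $B(n)=2^n$, the value for the flat torus.
His own constant is doubly exponential in $n$. Abresch ([Ab]) lowered it to $\exp(O(n^3))$,
which is the best published bound that we know of. The survey [Wi] discusses the problem and outlines
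a proof of the bound $10^{10n^4}$.

\vskip1mm

\noindent(0.3.2) Liu and Shen ([LS]) extended Gromov's argument to Alexandrov spaces.
Yamaguchi ([Ya]) gave another proof by collapsing methods, without an explicit constant.}
\end{remark}

Our main result determines the exponent up to a logarithmic factor.

\vskip2mm

\noindent{\bf Theorem A} {\it There is an absolute constant $C$ such that, for every $n$-dimensional
Alexandrov space $X$ and every field $\mathbb F$, the following holds:

\vskip1mm

\noindent{\rm(A1)} If $X$ has curvature $\geq0$, then
$$b(X;\mathbb F)\leq (n+1)^{Cn}.$$

\noindent{\rm(A2)} If $X$ has curvature $\geq-1$ and diameter $\leq D$, then
$$b(X;\mathbb F)\leq (n+1)^{Cn}\,e^{(n-1)D}.$$}

\begin{remark}{\rm
(0.4.1) By (A1) and the example of the torus, the optimal constant in Theorem 0.2 satisfies
$n\log2\leq\log B(n)\leq Cn\log(n+1)$. In (A1), $X$ need not be compact.
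In (A2), the exponential rate in $D$ is that of the volume growth of hyperbolic space.

\vskip1mm

\noindent(0.4.2) We do not prove the bound $2^n$, nor a bound $C^n$. Our proof gives $C=10^7$, which we have not
tried to optimize, so the gain over [Ab] is in the order of growth and not in low dimensions.

\vskip1mm

\noindent(0.4.3) Since (A1) holds for all fields, Smale's theorem on minimal Morse functions ([Sm]) shows that
a closed simply connected manifold of dimension $n\geq6$ with $\sec\geq0$ carries a Morse function with at most
$2(n+1)^{Cn+1}$ critical points.}
\end{remark}

Theorem A comes from a local statement. We write $B(A,\delta)$ for the open $\delta$-neighborhood of a set or point $A$.

\vskip2mm

\noindent{\bf Theorem B} {\it Let $X$ be an $n$-dimensional Alexandrov space with curvature $\geq-1$.
If $A\subset X$ can be covered by $N$ open balls of radius $\delta\leq1$, then the homomorphism
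$$H_*(A;\mathbb F)\to H_*(B(A,\delta);\mathbb F)$$
has rank at most $(n+1)^{Cn}N$, where $C$ is an absolute constant.}

\vskip2mm

Like Gromov, we estimate the homology of a ball by passing to smaller and smaller balls.
In his argument, each scale at which a covering is needed is paid for as if all $n$ dimensions were visible there,
and the radii drop by a factor exponential in $n$. We avoid both losses.

First, we compare a ball with a ball that is only $1+O(n^{-2})$ times larger, and we let all balls move along a common
gradient flow. Then the radii need only drop by a factor polynomial in $n$.
Second, before covering a ball we deform it into a subset, its {\it core}. At most moments of the flow,
the core is almost perpendicular to the configurations found at the earlier scales.
By Theorem 0.1, nets in the cores of different scales can then be multiplied into a single separated set.
So a packing estimate bounds the {\it product} of the covering numbers over all scales.

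\begin{remark}{\rm
Several ingredients have earlier sources. Measuring topology by the rank of a map between balls, and the filtration
argument in Lemma 1.8, are from [Gr]. Gradient flows in this setting are due to Sharafutdinov, Perelman and Petrunin (see [Pt]).
Yamaguchi ([Ya]), following Perelman, Kapovitch and Shioya--Yamaguchi, finds perpendicular directions at a maximum point of a
function built from averaged distance functions. Lemma 1.5 is a quantitative substitute for such a maximum point.
Counting points by moving them along geodesics goes back to Danzer and Gr\"unbaum ([DG]), and was used by Perelman to count
extremal points. The ball growing procedure in Lemma 1.7 is standard in graph theory (cf. [LiS]).}
\end{remark}

\section{Proof of Theorem B for the case of a small ball}

In this section, $X$ is an $n$-dimensional Alexandrov space with curvature $\geq-1$, and $\mathbb F$ is fixed.
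For a continuous map $F$, we let $\rk F\in\{0,1,\dots,\infty\}$ be the {\it maximum}, over $0\leq d\leq n$,
of the rank of $F_*$ on the singular homology $H_d(\,\cdot\,;\mathbb F)$. We put
$$P=10^8n^2,\qquad \eps=1/P,\qquad\text{so that}\qquad 10^6\,n\log_2P\leq P.\eqno{(1.1)}$$

\begin{prop}
If $p\in X$ and $P^{-2}\leq\rho\leq\frac32P^{-2}$, then
$$\rk\big(B(p,\rho)\hookrightarrow B(p,(1+\eps)\rho)\big)\leq P^{280000\,n}.$$
\end{prop}

\subsection{Preparations}

\noindent{\bf a. Packing and gradient flows}

\vskip1mm

Closed balls in $X$ are compact, $X$ has topological dimension $n$, and the points with tangent cone
$\mathbb R^n$ are dense ([BGP]). Moreover, $X$ is locally contractible ([Pe]).
So its open subsets are ANRs of dimension at most $n$, and have no homology above degree $n$.

A set is {\it $\delta$-separated} if distinct points of it are at distance $\geq\delta$. We have
$$\#Z\leq\Big(1+\frac{2\sinh R}{\delta}\Big)^n\quad\text{for every $\delta$-separated } Z\subset B(p,R).\eqno{(1.2)}$$
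Indeed, $Z$ is finite, so after moving $p$ slightly we may assume that $T_pX=\mathbb R^n$. By hinge comparison,
$\log_p$ maps $Z$ injectively to a $(\delta R/\sinh R)$-separated subset of a Euclidean $R$-ball. Now compare volumes.

Let $\lambda\geq0$. We call $g:X\to\mathbb R$ {\it $\lambda$-admissible} if it is $1$-Lipschitz and
$g(\gamma(t))-\lambda t^2/2$ is concave for each unit speed geodesic $\gamma$.
(If $\partial X\neq\emptyset$, we require this on the double of $X$, as in [Pt].)
Convex combinations and real-valued infima of $\lambda$-admissible functions are $\lambda$-admissible.
By Theorem 0.1, $(\cosh|q\,\cdot\,|)''\leq\cosh|q\,\cdot\,|$ along geodesics. Hence, for $0<R\leq1$,
$$f_{q,R}(x)=\frac{\min\{\cosh|qx|,\cosh R\}}{\sinh R}\quad\text{is $\frac2R$-admissible}.\eqno{(1.3)}$$

We recall the following facts from [Pt, \S1.3, \S2.1, \S2.2]. A $\lambda$-admissible function $g$ has a gradient
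$\nabla_xg\in T_xX$ of length $\leq1$ at each point. If $\uparrow_x^y$ is the direction of $[xy]$ at $x$, then
$$g(y)-g(x)\leq|xy|\,\langle\nabla_xg,\uparrow_x^y\rangle+\tfrac\lambda2|xy|^2.\eqno{(1.4)}$$
The gradient flow $\Phi_t:X\to X$, $t\geq0$, is a continuous semigroup, and $\Phi_t$ is $e^{\lambda t}$-Lipschitz.
A gradient curve $c(t)=\Phi_t(x)$ has right derivative $\nabla_{c(t)}g$ for every $t$.
Thus its speed is $s(t)=|\nabla_{c(t)}g|\leq1$, and $(g\circ c)'=s^2$ almost everywhere.
The Lipschitz bound for the flow shows that $e^{-\lambda t}s(t)$ is non-increasing.
Finally, (1.4) and the first variation formula give, for $y\in X$ and almost all $t$,
$$\frac{d}{dt}|y\,c(t)|^2\leq2\big(g(c(t))-g(y)\big)+\lambda|y\,c(t)|^2.\eqno{(1.5)}$$

\vskip2mm

\noindent{\bf b. Distance comparison for two minimal geodesics}

\vskip1mm

Put $\mu(x,y)=\cosh|xy|-1$. Note that $\frac12|xy|^2\leq\mu(x,y)\leq|xy|^2$ if $|xy|\leq1$.

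\begin{lemma}
Let $0<\omega\leq1$, and let $[xq]$ and $[x'q']$ have length $\leq1$. Define $y\in[xq]$ and $y'\in[x'q']$ by
$\sinh|xy|=\omega\sinh|yq|$ and $\sinh|x'y'|=\omega\sinh|y'q'|$. Then
\begin{align*}
(1+5\omega)\,\mu(y,y')\geq{}&\mu(x,x')+\omega^2\mu(q,q')\\
&+\omega\big(\mu(x,q')+\mu(x',q)-\mu(x,q)-\mu(x',q')\big).
\end{align*}
\end{lemma}

\noindent{\it Proof}. Put $\alpha=(1+\omega^2+2\omega\cosh|xq|)^{-1/2}$, and define $\alpha'$ similarly.
In the hyperboloid model, the point corresponding to $y$ is $\alpha(\tilde x+\omega\tilde q)$. So Theorem 0.1 says that
$\cosh|zy|\geq\alpha(\cosh|zx|+\omega\cosh|zq|)$ for all $z\in X$. Using this for $y$ and then for $y'$, we get
$$\frac{\cosh|yy'|}{\alpha\alpha'}\geq\cosh|xx'|+\omega\big(\cosh|xq'|+\cosh|x'q|\big)+\omega^2\cosh|qq'|.$$
From this we subtract
$$\frac1{\alpha\alpha'}\leq\frac{\alpha^{-2}+\alpha'^{-2}}2=1+\omega^2+\omega\big(\cosh|xq|+\cosh|x'q'|\big),$$
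and we note that the last expression is at most $1+5\omega$.\hfill$\Box$

\vskip2mm

\noindent{\bf c. Cores and balanced points}

\vskip1mm

In this part, $r>0$ and $0<\eta\leq\frac1{100}$.

\begin{defn}{\rm The {\it core} $K(c;r,\eta)$ is the set of $x\in B(c,3r)$ such that
$$f(x)\geq f(c)-\eta r\quad\text{for every $(\eta^2/r)$-admissible function } f.$$
The point $c$ is {\it $(g;r,\eta)$-balanced} if $g\leq g(c)+25\eta r$ on $K(c;r,\eta)$.}
\end{defn}

\begin{lemma}
For each $c\in X$ there is a homotopy $\Psi_\theta:X\to X$, $\theta\in[0,1]$, through $e^{4\eta}$-Lipschitz maps fixing $c$,
such that $\Psi_0=\mathrm{id}$ and $\Psi_1(B(c,2r))\subset K(c;r,\eta)$.
\end{lemma}

\noindent{\it Proof}. Let $h=\inf_f(f-f(c))$, where $f$ runs over all $(\eta^2/r)$-admissible functions.
Then $h$ is $(\eta^2/r)$-admissible and $h\leq0=h(c)$. We take the gradient flow of $h$ up to time $4r/\eta$.
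It fixes $c$ and is $e^{4\eta}$-Lipschitz. So a gradient curve $x(t)$ starting in $B(c,2r)$ stays in $B(c,3r)$.
Suppose that $h<-\eta r$ at its endpoint. Then $h<-\eta r$ along the whole curve, and (1.5) gives
$$\frac d{dt}|c\,x(t)|^2\leq-2\eta r+9\eta^2r\leq-\eta r.$$
This cannot hold for time $4r/\eta$, because $|c\,x(0)|^2<4r^2$.\hfill$\Box$

\begin{lemma}
Let $g$ be $\lambda$-admissible, and let $c(t)$, $t\geq t_0$, be a gradient curve of $g$.
Let $I=[t_0,t_0+T]$ with $T\leq1$ and $\lambda T\leq1$. Then $c(t)$ is $(g;r,\eta)$-balanced for all $t\in I$ outside
a set of measure at most $4\eta^{-6}r$.
\end{lemma}

\noindent{\it Proof}. We may assume that $T>4\eta^{-6}r$. Put $S=4\eta^{-4}r$, so that $S\leq\eta^2$ and $\lambda S\leq\eta^2$.
The function $u(t)=e^{-\lambda(t-t_0)}s(t)$ is non-increasing with values in $[0,1]$. Hence
$\int_I(u(t)-u(t+S))\,dt\leq S$, and so $u(t)-u(t+S)\leq\eta^2$ outside a set of measure at most $\eta^{-2}S=4\eta^{-6}r$.
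Fix such a $t$, and write $c=c(t)$ and $s=s(t)$. Then
$$s(t')\geq s-3\eta^2\quad\text{for all } t'\in[t,t+S].\eqno{(1.6)}$$

Let $x\in K(c;r,\eta)$, $x\neq c$. Note that $\frac\lambda2|cx|^2\leq\eta r$.
If $s\leq\eta$, then (1.4) gives $g(x)-g(c)\leq4\eta r$. So we assume that $s>\eta$, and thus $s-3\eta^2\geq\eta/2$.

Put $q=c(t+S)$ and $\ell=|cq|$. Then $\ell\leq\int_t^{t+S}s(t')\,dt'\leq S$.
Since $g(q)-g(c)=\int_t^{t+S}s(t')^2dt'$, (1.6) gives
$$\ell\geq g(q)-g(c)\geq\frac{\eta^2S}4=\frac r{\eta^2}\qquad\text{and}\qquad g(q)-g(c)\geq(s-3\eta^2)\,\ell.\eqno{(1.7)}$$
Let $\varphi$ be the angle between $\nabla_cg$ and $\uparrow_c^q$.
By (1.4) and (1.7), $s(1-\cos\varphi)\leq3\eta^2+\lambda\ell/2\leq4\eta^2$.
As $1-\cos\varphi\geq\varphi^2/5$ and $s\leq1$, it follows that $s\varphi\leq5\eta$.

Let $\psi$ be the angle between $\uparrow_c^q$ and $\uparrow_c^x$. By (1.3), $f=f_{q,2\ell}$ is $(1/\ell)$-admissible,
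and $1/\ell\leq\eta^2/r$ by (1.7). So the definition of the core and the first variation formula give
$$-\eta r\leq f(x)-f(c)\leq-\frac{|cx|\cos\psi}{2\cosh\ell}+\frac{9r^2}{2\ell}\leq-\frac{|cx|\cos\psi}{2\cosh\ell}+\eta r.$$
Hence $|cx|\cos\psi\leq5\eta r$. The angle between $\nabla_cg$ and $\uparrow_c^x$ differs from $\psi$ by at most $\varphi$. So by (1.4),
$$g(x)-g(c)\leq s|cx|(\cos\psi+\varphi)+\eta r\leq5\eta r+15\eta r+\eta r<25\eta r.\eqno{\Box}$$

\vskip2mm

\noindent{\bf d. Coverings by moving balls}

\begin{defn}{\rm A {\it moving ball} consists of a $\lambda$-admissible function $g$ with flow $\Phi$,
an interval $I=[t_0,t_1]$ with $\lambda|I|\leq\eps/100$, a gradient curve $c(t)$, $t\geq t_0$, of $g$, and a radius $\rho$.
Its {\it map} is
$$\Phi_{t_1-t_0}:\ B(c(t_0),\rho)\to B(c(t_1),(1+\eps)\rho).$$}
\end{defn}

\begin{lemma}
Let $0<\delta\leq\frac1{10}$. Let $Z\subset X$ be a non-empty finite set such that $\#(Z\cap B(z,4P\delta))<2^P$ for all $z\in Z$.
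Then $B(Z,\delta)$ is a finite union of open sets $U_\alpha\subset B(p_\alpha,4P\delta)$, $p_\alpha\in Z$, such that the number $M$ of
simplices of dimension $\leq n$ in their nerve satisfies
$$M\leq(\#Z)^3,\qquad\text{and also}\qquad M\leq P^n\,\#Z\ \text{ if $Z$ is $\delta$-separated}.$$
\end{lemma}

\noindent{\it Proof}. Put $N=\#Z$, and join two points of $Z$ by an edge if their distance is less than $4\delta$.
We partition $Z$ into clusters in rounds $k=1,2,\dots$

At the start of a round, all points not yet in a cluster are declared available. Pick an available point $v$, and let $D_j$ be the
ball of radius $j$ about $v$ in the graph spanned by the available points. Take the least $j\geq0$ with $\#D_{j+1}\leq2\,\#D_j$.
Then $\#D_i\geq2^i$ for $i\leq j$, so $j<P$ by assumption. We make $D_j$ a cluster with center $v$ and color $k$,
and declare all of $D_{j+1}$ unavailable. We repeat this until no point is available.

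Clusters of the same color are not joined by an edge, and each round uses at least half of the remaining points.
So at most $2^{1-k}N$ points have color $k$, and all colors are at most $1+\log_2N$.
For a cluster $\alpha$ with center $p_\alpha$, put $U_\alpha=B(\alpha,\delta)\subset B(p_\alpha,4P\delta)$.

For $z\in Z$, let $\Sigma(z)$ be the set of clusters that meet $B(z,2\delta)$. These clusters have distinct colors.
Each simplex of the nerve is contained in some $\Sigma(z)$: take $z$ within $\delta$ of a common point of its sets.
Therefore $M\leq N(2N-1)\leq N^3$.

Suppose that $Z$ is $\delta$-separated. If $k$ is the largest color in $\Sigma(z)$, then $\Sigma(z)$ has at most $k^{n+1}$ non-empty
subsets with at most $n+1$ elements. By (1.2), each point of color $k$ lies in $B(z,2\delta)$ for at most $6^n$ points $z\in Z$.
Using $k^{n+1}\leq(n+1)!\binom{k+n}{n+1}$, we get
$$M\leq6^nN\sum_{k\geq1}2^{1-k}k^{n+1}\leq6^n\,2^{n+2}(n+1)!\,N\leq P^nN.\eqno{\Box}$$

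\begin{lemma}
Let $Z,\delta,M$ be as in Lemma 1.7, and let $r\geq16P^2\delta$. Let $g$ be $\lambda$-admissible with flow $\Phi$, and let $T\geq0$
satisfy $(n+1)\lambda T\leq\eps/100$. Put
$$A=B(Z,\delta),\qquad W=B(\Phi_{(n+1)T}(Z),2r).$$
Then there are $z\in Z$, $j\in\{0,\dots,n\}$ and $\rho\in[r,\frac32r]$ such that the map $F$ of the moving ball with curve $\Phi_t(z)$,
interval $[jT,(j+1)T]$ and radius $\rho$ satisfies
$$\rk\big(\Phi_{(n+1)T}:A\to W\big)\leq M\cdot\rk F.$$
If $\#Z=1$, we can take $j=0$ and $\rho=r$. Then $\Phi_{nT}$ maps the target of $F$ into $W$, and $\Phi_{(n+1)T}|_A=\Phi_{nT}\circ F|_A$.
\end{lemma}

\noindent{\it Proof}. The case $\#Z=1$ is clear. In general, for $0\leq j\leq n+1$ put $\varrho_j=(1+2\eps)^jr\leq\frac32r$.
Let $\beta$ be the largest of the numbers
$$\rk\big(\Phi_T:B(\Phi_{jT}(z),\varrho_j)\to B(\Phi_{(j+1)T}(z),(1+\eps)\varrho_j)\big),\qquad z\in Z,\ \ 0\leq j\leq n.$$
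We must show that $\rk(\Phi_{(n+1)T}:A\to W)\leq M\beta$.

For a simplex $\sigma$ of the nerve of $\{U_\alpha\}$, put
$$V^j_\sigma=\bigcap_{\alpha\in\sigma}B(\Phi_{jT}(p_\alpha),\varrho_j).$$
Then $\bigcap_{\alpha\in\sigma}U_\alpha\subset V^0_\sigma$ and $V^{n+1}_\sigma\subset W$. For $\alpha,\alpha'\in\sigma$ we have
$|p_\alpha p_{\alpha'}|<8P\delta$, so their images under $\Phi_{jT}$ are within $16P\delta\leq\eps r$ of each other.
Hence, for any $\alpha\in\sigma$ and $j\leq n$,
$$V^j_\sigma\subset B(\Phi_{jT}(p_\alpha),\varrho_j)\ \stackrel{\Phi_T}{\longrightarrow}\
B(\Phi_{(j+1)T}(p_\alpha),(1+\eps)\varrho_j)\subset V^{j+1}_\sigma.$$
It follows that
$$\rk\big(\Phi_T:V^j_\sigma\to V^{j+1}_\sigma\big)\leq\beta.\eqno{(1.8)}$$

Let $\mathcal C^j$ be the total complex of the Mayer--Vietoris double complex whose $i$-th column is
$\bigoplus_{\dim\sigma=i}C_*(V^j_\sigma)$, where $C_*$ denotes singular chains and $\sigma$ runs over the same nerve for all $j$.
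Let $\mathcal C^j_{\leq i}$ be the subcomplex formed by the columns $0,\dots,i$.
The map $\Phi_T$ induces chain maps $\mathcal C^j\to\mathcal C^{j+1}$ that preserve the columns, and the augmentation is a chain map
$\mathcal C^{n+1}\to C_*(W)$. So each $H_d(\mathcal C^j_{\leq i})$ maps to $H_d(W)$.

Fix $d\leq n$. For $0\leq i\leq d$, let $L_i$ be the image of $H_d(\mathcal C^{d-i}_{\leq i})$ in $H_d(W)$, and put $L_{-1}=0$.
The double complex of the open covering $\{U_\alpha\}$ computes $H_*(A)$ and maps to $\mathcal C^0$.
Also, all chains of degree $d$ in $\mathcal C^0$ lie in $\mathcal C^0_{\leq d}$. So $L_d$ contains the image of $H_d(A)$.
Now consider the map
$$H_d\big(\mathcal C^{d-i}_{\leq i}\big)\to H_d\big(\mathcal C^{d-i+1}_{\leq i}/\mathcal C^{d-i+1}_{\leq i-1}\big)
=\bigoplus_{\dim\sigma=i}H_{d-i}\big(V^{d-i+1}_\sigma\big).$$
It factors through the direct sum of the maps $H_{d-i}(V^{d-i}_\sigma)\to H_{d-i}(V^{d-i+1}_\sigma)$.
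By (1.8), its rank is at most $M_i\beta$, where $M_i$ is the number of $i$-simplices.
By the exact sequence of the pair, its kernel is mapped into $L_{i-1}$.
Thus $\dim L_i\leq\dim L_{i-1}+M_i\beta$, and so $\dim L_d\leq M\beta$.\hfill$\Box$

\subsection{Proof of Proposition 1.1}

We will construct one moving ball for each {\it level} $l=0,1,2,\dots$ We denote its interval, curve and radius by $I_l$, $c_l$ and $\rho_l$,
and its map by $F_l:B_l\to B_l^+$. We denote by $B_l'\subset B_l^+$ the concentric ball of radius $(1+\frac\eps2)\rho_l$.
At level $0$ we take the function $0$, $I_0=\{0\}$, $c_0\equiv p$ and $\rho_0=\rho$. So $F_0$ is the inclusion in the proposition.
We will also find positive integers $N_l$ such that
$$\rk F_l\leq N_l^6\cdot\rk F_{l+1}.\eqno{(1.9)}$$
The main point is to bound $\prod_lN_l$.

\vskip2mm

\noindent{\bf Step 1.} To set up the construction.

\vskip1mm

{\it Scales.} Put $J=200$. Let $a_l=1700$ if $J$ divides $l$, and $a_l=100$ otherwise. Define
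$$r_0=P^{-2},\qquad r_{l+1}=P^{-a_l}r_l,$$
$$\tau_l=P^{-a_l-3},\qquad\delta_l=\tau_lr_l=P^{-3}r_{l+1},\qquad\eta_l=P^{-4}\tau_l^2.$$
For $b\geq0$, the levels $l=bJ+i$ with $1\leq i\leq J$ form the $b$-th {\it block}.
Their moving balls will all use one function $g_b$, and we will have
$$g_b\text{ is }\frac{2}{Pr_{bJ}}\text{-admissible},\qquad|I_l|=T_l:=P^{-2i}r_{bJ},\qquad r_l\leq\rho_l\leq\tfrac32r_l.\eqno{(1.11)}$$
The exponents are chosen so that
$$\eta_l^{-6}r_l\leq P^{-440}r_{bJ}\quad\text{for every level $l$ of the $b$-th block}.\eqno{(1.12)}$$
Indeed, for $i<J$ we have $\eta_l^{-6}=P^{1260}$ and $r_l\leq P^{-1700}r_{bJ}$.
For $i=J$ we have $\eta_l^{-6}=P^{20460}$ and $r_l=P^{-21600}r_{bJ}$.

(The reason for the blocks is the following. A new flow needs a large drop in scale, to have enough time for Lemma 1.5.
A large drop needs a fine net, and hence a center that is balanced with high accuracy.
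Inside a block the radii decrease much faster than the time intervals, which provides this accuracy.)

For $t\in I_l$, let $N_l(t)$ be the largest cardinality of a $\delta_l$-separated subset of $K(c_l(t);r_l,\eta_l)$.
The $\delta_l$-balls about the points of such a largest subset cover the core. By (1.2) and (1.1),
$$\text{a $\delta_l$-separated subset of a $3r_l$-ball has at most } P^{1704n}<2^P\text{ points}.\eqno{(1.13)}$$

\vskip1mm

{\it Records.} At the end of each block we will choose a point $o_l$ for each of its levels. We put $o_0=p$.
For each $i\in\{1,\dots,J\}$ we keep a {\it record} $(Y_i,k_i,m_i)$, consisting of a finite set, a level and an integer. It will satisfy
$$|o_{k_i}q|\leq10\,m_ir_{k_i},\qquad\mu(q,q')\geq\Big(\frac12-\frac{2m_i}{P^2}\Big)\tau_i^2r_{k_i}^2\eqno{(1.14)}$$
for all $q\in Y_i$ and $q'\in Y_i\setminus\{q\}$, and
$$\Big(\frac32\Big)^{m_i}\leq\#Y_i\leq P^{(a_i+4)n}.\eqno{(1.15)}$$
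By (1.15) and (1.1), $m_i\leq P/100$. At the start, each record is $(\{p\},0,0)$. The records change only at the end of a block.
The records at the beginning of the $b$-th block have $k_i\leq bJ$, and we use them to define
$$g_b=\frac1J\sum_{i=1}^J\frac1{\#Y_i}\sum_{q\in Y_i}f_{q,\,Pr_{k_i}}.\eqno{(1.16)}$$
By (1.3), $g_b$ is admissible as required in (1.11).

\vskip1mm

{\it Transitions.} The passage from level $l$ to level $l+1$ will always have the following form.
Let $\Phi'$ be the flow of the function of level $l+1$, and put $T=T_{l+1}$.
We will find a set $Z$ with $\#Z<2^P$, a map $E_l:B_l\to B(Z,2\delta_l)$ and an $e^{\eps/100}$-Lipschitz map $G_l:X\to X$ such that,
with $W=B(\Phi'_{(n+1)T}(Z),2r_{l+1})$,
$$G_l(W)\subset B'_l,\qquad F_l\simeq G_l\circ\Phi'_{(n+1)T}\circ E_l\ \text{ as maps } B_l\to B^+_l.\eqno{(1.17)}$$
Then Lemma 1.8 applies with $\delta=2\delta_l$ and $r=r_{l+1}$. We let the moving ball that it supplies be the one of level $l+1$,
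making the special choice stated there if $\#Z=1$. By (1.17) and Lemma 1.7,
$$\rk F_l\leq(\#Z)^3\cdot\rk F_{l+1}.\eqno{(1.18)}$$

\vskip2mm

\noindent{\bf Step 2.} To begin a block.

\vskip1mm

Let $l=bJ$ and $I_l=[t_0,t_1]$. Let $\Phi$ be the flow of level $l$, and $\Phi'$ the flow of $g_b$.

If $l=0$, let $Z_0$ be a largest $\delta_0$-separated subset of $B_0$, put $N_0=\#Z_0$, and let $E_0$ and $G_0$ be the identity maps.

If $l>0$, then Step 4 for the preceding block has supplied a time $t^*\in I_l$, the point $o_l=c_l(t^*)$,
and a largest $\delta_l$-separated set $Z_l\subset K(o_l;r_l,\eta_l)$ with $N_l=\#Z_l$.
Take $\Psi_\theta$ from Lemma 1.4 for $(o_l;r_l,\eta_l)$, and put
$$E_l=\Psi_1\circ\Phi_{t^*-t_0},\qquad G_l=\Phi_{t_1-t^*}.$$

In both cases, $E_l(B_l)$ lies in $B(Z_l,\delta_l)$. It also lies in $B(o_l,e^{\eps/50}\rho_l)$, because $4\eta_l\leq\eps/100$.
Let $Z$ consist of those $z\in Z_l$ for which $B(z,2\delta_l)$ meets $E_l(B_l)$.
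Up to time $(n+1)T=(n+1)P^{-2}r_l$, the flow $\Phi'$ moves points by at most $\eps r_l/100$.
Since $\delta_l$ and $r_{l+1}$ are at most $P^{-100}r_l$, it follows that $G_l(W)\subset B_l'$.
The homotopy in (1.17) is $G_l\circ\Psi_\theta\circ\Phi_{t^*-t_0}$ (omitted if $l=0$), followed by $G_l\circ\Phi'_t\circ E_l$
for $0\leq t\leq(n+1)T$. By the same estimates, it stays in $B_l'$.

So we obtain level $l+1$, and (1.18) implies (1.9). Moreover,
$$|o_l\,c_{l+1}(t)|\leq2r_l\quad\text{for all } t\in I_{l+1}.\eqno{(1.19)}$$

\vskip2mm

\noindent{\bf Step 3.} To pass from level $l$ to level $l+1$ inside a block.

\vskip1mm

Now $J$ does not divide $l$, and $\Phi'=\Phi$. Write $I_l=[t_0,t_1]$, and put
$$\nu(t)=\min\{N_l(t'):\ t_0\leq t'\leq t\}.$$
This function is non-increasing, and $1\leq\nu<2^P$ by (1.13). So if we divide $I_l$ into $P$ equal parts, then
some part $[u,u']$ has $\nu(u)<2\nu(u')$. It follows that
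$$\nu(u)\leq2\nu(u')-1\leq\nu(u')^2\leq N_l(t)^2\quad\text{for all } t\in[u,u'].\eqno{(1.20)}$$

Choose $t'\in[t_0,u]$ with $N_l(t')=\nu(u)$, and take $\Psi_\theta$ from Lemma 1.4 for $(c_l(t');r_l,\eta_l)$.
Since $(n+1)T=(n+1)P^{-2}T_l\leq u'-u$, we can put
$$E_l=\Phi_{u-t'}\circ\Psi_1\circ\Phi_{t'-t_0},\qquad G_l=\Phi_{t_1-u-(n+1)T}.$$
The core at $c_l(t')$ is covered by $\nu(u)$ balls of radius $\delta_l$. Hence $E_l(B_l)$ is covered by at most $\nu(u)$ balls of radius $2\delta_l$,
each of which meets it. Let $Z$ be the set of their centers.
As $E_l(B_l)\subset B(c_l(u),e^{\eps/50}\rho_l)$, we have
$$|c_l(t)\,\Phi_{t-u}(z)|\leq e^{\eps/100}\big(e^{\eps/50}\rho_l+2\delta_l\big)\leq\Big(1+\frac\eps4\Big)\rho_l$$
for $z\in Z$ and $t\in[u,t_1]$. So $G_l(W)\subset B_l'$. The homotopy in (1.17) is
$\Phi_{t_1-t'}\circ\Psi_\theta\circ\Phi_{t'-t_0}$, which stays in $B'_l$.

Thus we obtain level $l+1$. We shift its time parameter by $u$, so that $c_{l+1}(t)=\Phi_{t-u}(z)$ for some $z\in Z$, and
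$I_{l+1}\subset[u,u']\subset I_l$. By the last estimate, (1.18) and (1.20), {\it every} $t\in I_{l+1}$ satisfies
$$|c_l(t)\,c_{l+1}(t)|\leq2r_l\qquad\text{and}\qquad\#Z\leq N_l(t)^2,\quad\rk F_l\leq N_l(t)^6\cdot\rk F_{l+1}.\eqno{(1.21)}$$

\vskip2mm

\noindent{\bf Step 4.} To choose a balanced time at the end of a block.

\vskip1mm

Suppose that the moving balls of the $b$-th block have been constructed.
Their intervals are nested, and the last one has length $P^{-400}r_{bJ}$.
By Lemma 1.5 and (1.12), the exceptional times of all $J$ levels have total measure at most $4JP^{-440}r_{bJ}$, which is smaller.
So there is $t^*\in I_{(b+1)J}$ such that, for every level $l$ of the block,
$$o_l:=c_l(t^*)\ \text{ is $(g_b;r_l,\eta_l)$-balanced}.\eqno{(1.22)}$$
Put $N_l=N_l(t^*)$, and let $Z_l\subset K(o_l;r_l,\eta_l)$ be a $\delta_l$-separated set with $N_l$ points.
Then (1.21) gives (1.9) for the levels treated in Step 3. By (1.19) and (1.21), $|o_ko_{k+1}|\leq2r_k$ for all the points chosen so far. Hence
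$$|o_ko_l|\leq3r_k\quad\text{for } k\leq l.\eqno{(1.23)}$$

\vskip2mm

\noindent{\bf Step 5.} To update the records.

\vskip1mm

For each level $l=bJ+i$ of the block, we update the $i$-th record $(Y,k,m)$ as follows.
All records mentioned on the way are the old ones, which define $g_b$.
If $N_l=1$, the record is left unchanged. If $N_l\geq2$, we will replace it by a record $(Y',l,m+1)$ with
$$\#Y'\geq\tfrac34N_l\cdot\#Y\geq\max\big\{\tfrac32,\sqrt{N_l}\big\}\cdot\#Y.\eqno{(1.24)}$$

Write $\eta=\eta_l$, $\tau=\tau_l=\tau_i$, $R=Pr_k$ and $\omega=r_l/r_k\leq P^{-1700}$.
By (1.3) and (1.12), each function $f$ in the sum (1.16) is $(\eta^2/r_l)$-admissible.
So for $x\in Z_l$ all the numbers $f(x)-f(o_l)+\eta r_l$ are nonnegative, by the definition of the core.
By (1.22), their average with the weights of (1.16) is at most $26\eta r_l$. In particular, the numbers
$$w(x,q)=f_{q,R}(x)-f_{q,R}(o_l)+\eta r_l,\qquad q\in Y,$$
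are nonnegative and have mean at most $26J\eta r_l$. Call $(x,q)\in Z_l\times Y$ {\it good} if $w(x,q)\leq104J\eta r_l$.
By Markov's inequality, at least three quarters of all pairs are good.

For $x\in Z_l$ and $q\in Y$, (1.14) and (1.23) give
$$|xq|\leq3r_l+3r_k+10mr_k\leq(10m+4)r_k<R\leq P^{-1}.\eqno{(1.25)}$$
Thus $f_{q,R}(x)=\cosh|qx|/\sinh R$. So for two good pairs $(x,q)$ and $(x',q')$,
\begin{align*}
&\omega\big(\mu(x,q')+\mu(x',q)-\mu(x,q)-\mu(x',q')\big)\\
&\qquad=\omega\sinh R\,\big(w(x,q')+w(x',q)-w(x,q)-w(x',q')\big)\\
&\qquad\geq-2Pr_l\cdot208J\eta r_l\ \geq\ -P^{-2}\tau^2r_l^2.
\end{align*}
Put $\gamma=\frac12-2mP^{-2}$. If $x\neq x'$, then $\mu(x,x')\geq\frac12\delta_l^2\geq\gamma\tau^2r_l^2$.
If $q\neq q'$, then $\omega^2\mu(q,q')\geq\gamma\tau^2r_l^2$ by (1.14).

To each good pair $(x,q)$ we assign a point $y\in[xq]$ with $\sinh|xy|=\omega\sinh|yq|$, and we let $Y'$ be the set of these points.
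By Lemma 1.2, the points $y,y'$ assigned to two different good pairs satisfy
$$\mu(y,y')\geq\frac{\gamma-P^{-2}}{1+5\omega}\,\tau^2r_l^2\geq(\gamma-2P^{-2})\,\tau^2r_l^2.$$
In particular they are distinct, which proves (1.24). By (1.25),
$$|o_ly|\leq3r_l+\omega\sinh|xq|\leq3r_l+(10m+5)r_l\leq10(m+1)r_l.$$
So $(Y',l,m+1)$ satisfies (1.14). The lower bound in (1.15) follows from (1.24).
Since $m\leq P/100$, the set $Y'$ is $\frac12\tau r_l$-separated and lies in $B(o_l,\frac15Pr_l)$.
Then (1.2) gives $\#Y'\leq(P/\tau)^n=P^{(a_i+4)n}$, which is the upper bound in (1.15).

The new records define $g_{b+1}$ by (1.16), and we return to Step 2. This completes the construction.

\vskip2mm

\noindent{\bf Step 6.} To estimate $\rk F_0$.

\vskip1mm

By (1.24) and (1.15), $\prod_{b\geq0}N_{bJ+i}\leq P^{2(a_i+4)n}$ for each $i\in\{1,\dots,J\}$.
Since $\sum_{i=1}^J(a_i+4)=22400$, and $N_0\leq P^{1704n}$ by (1.13), we get
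$$\prod_{l\geq0}N_l\leq P^{46504\,n}.\eqno{(1.26)}$$
In particular, there is $l_0$ such that $N_l=1$ for all $l\geq l_0$.

We claim that $F_{l_0}$ is null-homotopic. For $l\geq l_0$, the set $Z$ in the transition from level $l$ is a single point.
So (1.17) and the last part of Lemma 1.8 give
$$F_l\simeq G_l'\circ F_{l+1}\circ E_l,$$
where $E_l$ maps $B_l$ into $B_{l+1}$, and $G'_l=G_l\circ\Phi'_{nT_{l+1}}:B^+_{l+1}\to B'_l$ is $2$-Lipschitz.
By iteration, for every $l>l_0$ the map $F_{l_0}$ is homotopic to a map whose image lies in $B'_{l_0}$ and has diameter at most
$2^{l-l_0}\cdot4r_l$. This number tends to $0$. The closure of $B'_{l_0}$ is a compact subset of the locally contractible space $B^+_{l_0}$.
Hence all its subsets of sufficiently small diameter are contractible in $B^+_{l_0}$, and the claim follows.

Thus $\rk F_{l_0}\leq1$. By (1.9) and (1.26), $\rk F_0\leq P^{6\cdot46504\,n}\leq P^{280000\,n}$.\hfill$\Box$

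\section{Proofs of Theorems A and B}

\noindent{\bf Proof of Theorem B}.

Multiplying the metric by $1/\delta\geq1$ preserves the lower curvature bound $-1$, so we may assume that $\delta=1$.
We may also assume that $A\neq\emptyset$.
Put $\delta'=P^{-5}$, and let $Z$ be a maximal $\delta'$-separated subset of $A$. Then $A\subset B(Z,\delta')$.
By (1.2), $\#Z\leq P^{6n}N$, and a ball of radius $4P\delta'$ contains at most $(10P)^n<2^P$ points of $Z$.

We apply Lemma 1.8 to $Z$ and $\delta'$, with $g=0$, $T=0$ and $r=P^{-2}$. Here $W\subset B(A,1)$, and $M\leq P^n\#Z$ by Lemma 1.7.
The map $F$ is an inclusion of the kind treated in Proposition 1.1. Therefore
$$\rk\big(A\hookrightarrow B(A,1)\big)\leq P^{280007\,n}N.$$
We sum over the degrees $0,\dots,n$, and recall that $B(A,1)$ has no homology in higher degrees.
Since $P\leq(n+1)^{27}$, the total rank is at most $(n+1)^{C_0n}N$ with $C_0=8\cdot10^6$.\hfill$\Box$

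\vskip2mm

\noindent{\bf Proof of Theorem A}.

(A1) Take finitely many linearly independent classes in $H_*(X;\mathbb F)$. They are represented by cycles in some ball.
Since $X$ has curvature $\geq0$, we can rescale so that this ball is $A=B(p,1)$.
By Theorem B with $\delta=N=1$, the number of classes is at most $(n+1)^{C_0n}$.

\vskip1mm

(A2) If $n=1$, then $X$ is a segment or a circle, so let $n\geq2$. Let $N$ be the cardinality of a maximal $1$-separated subset of $X$.
The unit balls about its points cover $X$, and the balls of radius $\frac12$ are disjoint. If $D<1$, then $N=1$.
Otherwise, the Bishop--Gromov inequality for Alexandrov spaces ([BGP, \S10]) gives
$$N\leq\frac{\int_0^D\sinh^{n-1}t\,dt}{\int_0^{1/2}\sinh^{n-1}t\,dt}\leq n\,2^n\,e^{(n-1)D}.$$
Theorem B with $A=X$ and $\delta=1$ now gives $b(X;\mathbb F)\leq(n+1)^{(C_0+2)n}e^{(n-1)D}$.\hfill$\Box$

\end{document}
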